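\documentclass{article}

\usepackage{amsmath,amsthm}

\def\Int{\operatorname{Int}}
\def\bord{\partial}
\let\bydef\emph

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newenvironment{rems}{\bigskip\emph{Remarks.}\begin{itemize}}{\end{itemize}}
\newenvironment{concrems}{\bigskip\emph{Concluding remarks.}\begin{itemize}}{\end{itemize}}

\def\Rr{\mathbf{R}}
\def\Zz{\mathbf{Z}}
\def\Hh{\mathbf{H}}
\def\calO{\mathcal{O}}

\begin{document}
\title{A counterexample to tameness for nonpositively curved open $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct a complete Riemannian $3$-manifold with sectional curvature
between $-1$ and $0$, positive injectivity radius and finitely generated
fundamental group, which is not the interior of any compact manifold.
Thus the Tameness Theorem does not extend to nonpositive curvature.
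\end{abstract}

\section{Introduction}
An open $3$-manifold is \bydef{tame} if it is homeomorphic to the interior
of a compact manifold. Finite generation of the fundamental group does not
imply tameness~\cite{whitehead}, even when the universal cover is
$\Rr^3$~\cite{st,fg}. One would like to know which Riemannian hypotheses
rule out the pathologies of open $3$-manifolds. Maillot~\cite{maillot}
gave an answer for the existence of a spherical decomposition, in terms of
metrics of bounded geometry. For tameness, the main answer is the solution
of Marden's conjecture~\cite{marden} by Agol~\cite{agol} and
Calegari-Gabai~\cite{cg}, following work of Bonahon~\cite{bonahon}: a
complete hyperbolic $3$-manifold with finitely generated fundamental group
is tame. Bowditch~\cite{bowditch}, building on these papers and on
Soma's~\cite{soma}, extended this to pinched negative curvature
$-b^2\le K\le -a^2<0$.

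Does the same hold for $K\le0$? In the simply connected case it does, by
the Cartan-Hadamard Theorem. The general case is posed as an open problem in
Belegradek's survey~\cite[Question~2.6]{belegradek}, together with its
variant for $-1\le K\le0$. We show that the answer to both is negative, even
for metrics of \bydef{bounded geometry}, that is, with bounded sectional
curvature and injectivity radius bounded away from zero.

\begin{theo}[Main Theorem]\label{main}
There is a connected, orientable, open $3$-manifold $M$ such that:
\begin{enumerate}
\item $M$ carries a complete $C^\infty$ Riemannian metric of bounded
geometry with $-1\le K\le0$;
\item $\pi_1M$ is a free group of finite rank;
\item $M$ is not tame.
\end{enumerate}
\end{theo}

\begin{rems}
\item The theorem shows that one cannot allow $a=0$ in Bowditch's result.
Schroeder~\cite[Appendix~2]{bgs} obtained a positive answer when
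$-1\le K\le0$ and the injectivity radius tends to zero at infinity; that
last hypothesis cannot be dropped either.
\item By~\cite{bowditch}, $M$ has no complete metric of pinched negative
curvature. By the solution of Simon's conjecture (see~\cite{canary}), it
does not cover the interior of a compact manifold.
\item Here is the plan. We cut quotients of $\Hh^2\times\Rr$ along flat
half-planes and get complete manifolds whose boundary planes come
arbitrarily close to one another. Gluing finitely many of them gives an
incomplete manifold. Arithmetic in $\Zz[\frac{1+\sqrt5}2]$ shows that there
is essentially one way to leave it in finite length, and that its completion
is obtained by adding one totally geodesic plane. We arrange that the ray
leading to this plane is knotted infinitely often. Then $M$ is the double of
the completion.
\item Several ingredients have classical models. Incomplete gluings of
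complete pieces appear in Thurston's notes~\cite[Chapter~3]{thurston}. Wild
arcs go back to Fox and Artin~\cite{fa}, and we detect ours with Fox's
$3$-colorings. Testing tameness on complements of compact polyhedra is due to
Tucker~\cite{tucker}, and the link between wildness and large scale knotting
in the universal cover appears in Freedman-McMullen~\cite{fm}.
Lemma~\ref{smoothing} plays the role of the Gromov-Thurston
smoothing~\cite{gt}. Its proof uses the known relation between Codazzi
tensors and convex functions on Minkowski space (see~\cite{bs}).
\end{rems}

Standard facts on CAT(0) spaces and quasi-geodesics, for which we refer
to~\cite{bh}, are used freely.

\section{Topological preliminaries}
This section gives a criterion for a double not to be tame. No metric is
involved.

Let $M_0$ be a connected $3$-manifold without boundary, split by finitely
many disjoint properly embedded planes into \bydef{pieces} whose universal
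covers are contractible. Fix a basepoint on each plane. Let $X$ be the
universal cover of $M_0$ and $\Gamma$ its deck group. The lifts of the planes
are called \bydef{walls}; each has a basepoint. They split $X$ into
\bydef{chambers}, and the dual graph is a tree.

A \bydef{passage} is a path in a chamber joining two distinct walls. A
\bydef{chain} is a sequence of passages, each of which starts where the
previous one ends, on the other side of the wall. We use the same words for
the projections to $M_0$. A \bydef{curtain} for an embedded passage $\alpha$
in a chamber $B$ is a locally flat surface $D$, closed as a subset of $B$,
such that $\bord D=\alpha\cup(D\cap\bord B)$ and $D$ meets each of the two
walls joined by $\alpha$ in a single ray.

Let $\rho\subset M_0$ be a properly embedded ray which avoids the basepoints
and is an infinite chain, with a curtain chosen for each of its passages. A
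\bydef{descent} is a pair $(\alpha,\beta)$ of lifts to the same chamber of
two passages of $\rho$, with $\beta$ the later of the two, such that:
\begin{itemize}
\item the four walls joined by $\alpha$ and $\beta$ are distinct, and the
curtains $D_\alpha,D_\beta$ are disjoint;
\item $D_\alpha$ misses both walls of $\beta$, and $D_\beta$ misses the
initial wall of $\alpha$;
\item $D_\beta$ meets the terminal wall of $\alpha$ in a single line, which
separates the basepoint from the endpoint of $\alpha$.
\end{itemize}

\begin{prop}\label{criterion}
Suppose that $M_0$ is the interior of a manifold $\bar M_0$, in which the
closure of $\rho$ is a tame arc ending on $\bord\bar M_0$. Assume that the
piece lying behind the initial point of $\rho$ is not simply connected, that
each compact subset of $M_0$ meets the projections of only finitely many
curtains, and that there are descents arbitrarily far along $\rho$. Then the
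double $M$ of $\bar M_0$ contains a finite tame graph whose complement has
infinitely generated fundamental group. In particular, no finite cover of
$M$ is tame.
\end{prop}

\begin{proof}
In the piece behind the initial point of $\rho$, choose an embedded essential
loop and an arc joining it to that point, both otherwise disjoint from
$\rho$. Let $G$ be their union with $\rho$, and let $G'\subset M$ be the
double of the closure $\bar G$. Then $M-G'$ retracts onto
$\bar M_0-\bar G$, whose interior is $M_0-G$. The complement of a finite tame
graph in a tame manifold has finitely generated fundamental group. So it
suffices to prove that $\pi_1(M_0-G)$ is not finitely generated.

Assume that it is carried by a finite connected graph $Y\subset M_0-G$,
which we may take to contain the basepoints. Let $Q\supset Y$ be a compact
set meeting each plane in a disk, and let $\tilde Y,\tilde Q$ be the
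preimages in $X$. Choose a descent $(\alpha,\beta)$ so far out that the
curtains of $\alpha$ and of all later passages miss $\tilde Q$.

Let $L_0$ be the lift of $\rho$ containing $\alpha$, extended backwards to a
proper line by lifting the arc and then running forever around the loop. Let
$g\in\Gamma$ be such that $\beta\subset gL_0$. Put $L_m:=g^mL_0$ and
$L:=\bigcup_{m\in\Zz}L_m$. Each $L_m$ follows a ray in the dual tree. Glue
abstract copies of these rays by identifying the vertex of $g^m\alpha$ on the
$m$-th with the vertex of $g^m\beta$ on the $(m+1)$-st. The result is a tree.
Its map to the dual tree is locally injective, because the four walls of a
descent are distinct, hence injective. Thus $L$ is a closed $1$-submanifold
meeting each wall at most once, and the only chambers met by two of the lines
are those containing a pair $g^m(\alpha,\beta)$.

The graph $\tilde Y$ is connected and carries the fundamental group of the
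preimage of $M_0-G$. By general position it also carries $\pi_1(X-L)$. Hence
\emph{for any covering of $X-L$, a section over $\tilde Y$ extends to a
global section.} We build a $3$-fold covering for which this fails.

For $k\in\Zz/3$ let $r_k$ be the involution $z\mapsto2k-z$ of $\Zz/3$. Give
the passage $g^m\alpha$ the color $0$, and all later passages of $L_m$ the
color $(-1)^m$. Let $U_m$ be the closed side of the initial wall of
$g^m\alpha$ which contains the earlier part of $L_m$. Since $U_m$ is
contractible, $U_m-L$ has a double covering which is nontrivial on the
meridian of $L_m$. Over $U_m-L$ we take this covering together with a trivial
sheet labelled $0$. If $B$ is a chamber contained in no $U_m$, we take
$(B-L)\times\Zz/3$, cut it along the curtain of each passage of $L\cap B$,
and reglue by $r_k$, where $k$ is the color of the passage. The sheets over
$B\cap\tilde Q$ keep their labels.

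Let $W$ be a wall between two of these sets. We compare the two monodromies
of $W-L$, based in the disk $W\cap\tilde Q$. If $W$ misses $L$, both are
trivial. Otherwise the monodromy seen from either side is $r_k$, where $k$ is
the color on that side ($0$ for $U_m$), with one exception. On the terminal
wall of $g^m\alpha$, seen from the chamber of $g^m\alpha$, the loop must
cross the curtain of $g^m\beta$ on its way out and on its way back. That
curtain has color $k=(-1)^{m+1}$, so the monodromy is
$$r_kr_0r_k=r_{2k}=r_{(-1)^m}.$$
In all cases the two monodromies agree. We may therefore glue the coverings
along $W-L$ so as to preserve the labels over the disk.

The label $0$ defines a section over $\tilde Y$. It does not extend over the
punctured terminal wall of $\alpha$, since $r_1(0)\ne0$. This contradiction
ends the proof.
\end{proof}

\section{Slits in $\Hh^2\times\Rr$}

Let $\varphi=\frac{1+\sqrt5}2$ and $\calO=\Zz[\varphi]$, and write
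$d\mapsto\bar d$ for the Galois conjugation. The units of $\calO$ are the
numbers $\pm\varphi^m$, and no element has norm $\pm2$. Given
$e\in\calO-\{0\}$, we call $d\in\calO$ \bydef{intermediate} for $e$ if
$\bar d$ lies strictly between $0$ and $\bar e$. When $e$ is a unit we put
$$(e^-,e^+):=(\varphi e,\varphi^2e)\ \text{ if }e>0,\qquad
(e^-,e^+):=(\varphi^2|e|,\varphi|e|)\ \text{ if }e<0.$$

\begin{lem}\label{units}
If no intermediate element lies between $0$ and $e$, then $e$ is a unit. If
$e$ is a unit, then $-e^-$ and $e^+$ are intermediate, and no intermediate
element lies strictly between them.
\end{lem}

\begin{proof}
Multiplying by a unit, we may assume $1\le e<\varphi^2$ and $\bar e>0$. If
$e>1$ and $1$ is not intermediate, then $0<e\bar e<3$. So $e$ has norm $1$
and is an even power of $\varphi$, which is absurd. If $e=1$, an intermediate
$d$ with $|d|\le\varphi^2$ has $|d\bar d|<3$, so it is a unit. The
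intermediate units are the $(-\varphi)^k$ with $k\ge1$.
\end{proof}

View $\calO$ as a lattice in $\Rr^2$ through $d\mapsto(d,\bar d)$. Cut the
flat torus $\Rr^2/\calO$ open along the segment $[-\frac12,0]\times\{0\}$.
This gives a compact one-holed torus $T$. Let $F=\pi_1T$ and let
$c\colon F\to\calO$ be the natural epimorphism. The universal cover
$\tilde T$ has a $c$-equivariant developing map to $\Rr^2$; we write $p_1$
for the abscissa of the image of $p\in\tilde T$. Let
$\ell\colon[0,\infty)\to\tilde T$ be a geodesic ray developing to
$s\mapsto(s,0)$. No horizontal line contains two lattice points, so $\ell$
meets $\bord\tilde T$ only at $\ell(0)$, and its translates are pairwise
disjoint. We record the following observation.

\medskip
(*) Suppose that a vertical segment $J\subset\Int\tilde T$ joins $\ell(s)$ to
$g\ell$, and put $e=-c(g)$. Then $J$ ends at $g\ell(s+e)$. The translates
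$h\ell$ separating $\ell$ from $g\ell$ are those crossing $J$. There is one
for each intermediate $d>-s$, and it satisfies $c(h)=-d$.
\medskip

Let $e$ be a unit with $|e|$ large. By Lemma~\ref{units}, if
\begin{equation}\label{range}
\max(0,-e)<s<e^--1,
\end{equation}
then the segment from $(s,0)$ to $(s,-\bar e)$ avoids the cuts. So it lifts
to a segment from $\ell(s)$ to a translate $g_e\ell$. By continuity
$g_e\in F$ does not depend on $s$, and $c(g_e)=-e$.

Now realize $F$ as a convex cocompact Fuchsian group with domain of
discontinuity $\Omega\subset\bord\Hh^2$, so that $\tilde T$ is equivariantly
homeomorphic to $\Hh^2\cup\Omega$. Fix also an equivariant quasi-isometric
embedding $q\colon\tilde T\to\Hh^2$. The homeomorphism turns $\ell$ into an
arc joining a point of $\Omega$ to the limit point of $q\circ\ell$. Let
$\sigma$ be the geodesic with the same endpoints.

No $h\ne1$ fixes that limit point. Otherwise the orbit of a point under the
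positive powers of $h$ or of $h^{-1}$ would follow $\ell$. Developing, $c(h)$
would be a nonzero horizontal lattice vector. So the translates of $\ell$ are
disjoint arcs with distinct endpoints in the closed disk. Consequently the
translates of $\sigma$ are disjoint, and \emph{$h\sigma$ separates $\sigma$
from $g\sigma$ if and only if $h\ell$ separates $\ell$ from $g\ell$.}

The initial point of $\sigma$ has a neighborhood in $\Omega$ with disjoint
translates. We can therefore choose coordinates $(t,y)\in\Rr^2$ on $\Hh^2$ in
which the metric is $dy^2+\exp(-2y)\,dt^2$, the geodesic $\sigma$ is
$y\mapsto(0,y)$, and the translates of
$$V:=\{|t|\le2\}$$
are pairwise disjoint. By the Morse Lemma, there is an increasing
quasi-isometry $\eta$ of $[0,\infty)$ such that $\sigma(y)$ stays at bounded
distance from $q(\ell(\eta(y)))$. Put $\eta(y)=0$ for $y<0$. Suppose that a
point $h(t,y)\in hV$ lies at bounded distance from $q(p)$. Then $y$ is
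bounded below, so $h^{-1}p$ lies at bounded distance from $\ell(\eta(y))$,
and
\begin{equation}\label{abscissa}
\eta(y)=p_1-c(h)+O(1).
\end{equation}

For $\kappa\in\{1,60\}$, let $F$ act on $\Hh^2\times\Rr$ by
$h(z,x)=(hz,x+\kappa c(h))$. The \bydef{slits} are the translates of the flat
half-plane
$$S:=\sigma\times(-\infty,0].$$
The point $h(\sigma(y),-\xi)$ of $hS$ is said to have \bydef{coordinates}
$(\xi,y)$. Later the metric will be changed on the translates of a set of the
form
$$Z:=\{|t|\le1,\ |x|\le x_0+\delta\max(y,0)\}.$$

We now single out some short segments between slits. For $n\in\Zz$ put
$$\kappa_{2n}=1,\quad e_{2n}=\varphi^{6n},\qquad
\kappa_{2n+1}=60,\quad e_{2n+1}=-\varphi^{6n-1},$$
and for $j\in\Zz$ put $\xi_j=-\sum_{i<j}\kappa_ie_i$ and
$\eta_j=\sum_{i<j}e_i$. Summing the geometric series gives
\begin{equation}\label{values}
\begin{aligned}
(\xi_{2n},\eta_{2n})&=\varphi^{6n}\,(2.129\ldots,\ 0.0225\ldots),\\
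(\xi_{2n+1},\eta_{2n+1})&=\varphi^{6n}\,(1.129\ldots,\ 1.0225\ldots).
\end{aligned}
\end{equation}
We write $g_j$ for $g_{e_j}$. Statements involving the index $j$ refer to the
action with $\kappa=\kappa_j$.

\begin{lem}\label{standard}
There are $\delta>0$, and for all large $j$ a number $y_j$ and a geodesic
segment $\alpha_j\subset\Hh^2\times\{-\xi_j\}$, such that the following hold
for every $x_0>0$.
\begin{enumerate}
\item The translates of $S\cup Z$ are disjoint and form a locally finite
family.
\item $\alpha_j$ joins the point $(\xi_j,y_j)$ of $S$ to the point
$(\xi_{j+1},y_{j+1})$ of $g_jS$. We have $\eta(y_j)=\eta_j+O(j)$, and the sum
of the lengths of the $\alpha_j$ is finite.
\item Fix $R>0$. For $j$ large, the $R$-neighborhood of $\alpha_j$ in the
closed slab between $\sigma\times\Rr$ and $g_j\sigma\times\Rr$ misses all
translates of $Z$ and all slits other than $S$ and $g_jS$. It meets the
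boundary of the slab only in these two slits.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of (1): disjointness holds because $S\cup Z\subset V\times\Rr$. Suppose
that $h$ sends $(t,y,x)\in S\cup Z$ into a given compact set.
By~\eqref{abscissa}, $x=-\kappa c(h)+O(1)=\kappa\eta(y)+O(1)$. If $\delta$ is
small, the inequality $x\le x_0+\delta\max(y,0)$ then bounds $\eta(y)$. This
leaves finitely many possibilities for $h$.

Proof of (2): by~\eqref{values}, for $j$ large $\eta_j$ lies in the
interval~\eqref{range} of $e_j$, at distance at least $|e_j|/50$ from its
ends. Along this interval $\ell$ is within distance $1$ of $g_j\ell$. So the
corresponding part of $\sigma$ stays at bounded distance from $g_j\sigma$,
and away from its ends the two geodesics are exponentially close. Precisely,
if $|\eta(y)-\eta_j|\le|e_j|/100$, the distance from $\sigma(y)$ to the
nearest point $g_j\sigma(y')$ is exponentially small in $|e_j|$, and
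$\eta(y')=\eta(y)+e_j+O(1)$ by~\eqref{abscissa}. Start from a large index and
a value $y_j$ with $\eta(y_j)=\eta_j+O(1)$, and define $y_{j+1}:=y_j'$
inductively. Let $\tau_j$ be the segment from $\sigma(y_j)$ to
$g_j\sigma(y_{j+1})$, and put $\alpha_j:=\tau_j\times\{-\xi_j\}$. Since
$\xi_{j+1}=\xi_j-\kappa_je_j$, this proves~(2).

Proof of (3): seen from $\tau_j$, the strip between $\sigma$ and $g_j\sigma$
has two ideal arcs, whose visual sizes tend to zero. So for $j$ large, a
geodesic in this strip passing within $R$ of $\tau_j$ separates $\sigma$ from
$g_j\sigma$. Let $hV$, with $h\ne1,g_j$, meet the strip within $R$ of
$\tau_j$. Then $hV$ lies in the strip and $h\sigma$ separates. By~(*) and
Lemma~\ref{units}, $c(h)=-d$ with $d\ge e_j^+$.

Consider a point $h(t,y,x)$ of our neighborhood with $|t|\le2$.
By~\eqref{values} we have $\xi_j<0.9\,\kappa_je_j^+$, so
$$x\ge\kappa_jd-\xi_j-R\ge d/10-R.$$
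On the other hand $\eta(y)=\eta_j+d+O(j)\le3d$ for $j$ large. Thus $x$ tends
to $+\infty$ with $j$, and $\max(y,0)/x$ is eventually bounded by a constant
independent of $R$. For $h=1$ and $h=g_j$ the same holds with $-x$ in place
of $x$, directly by~\eqref{values}. Taking $\delta$ small enough gives~(3).
\end{proof}

Fix such a $\delta$. Let $B_\kappa$ be the space obtained by cutting
$\Hh^2\times\Rr$ open along all slits. It is a $3$-manifold whose boundary
components, which we call walls, are planes. The wall $hW$ coming from $hS$
consists of two copies of $hS$, its \bydef{faces}, joined along their edge.
Its basepoint is the point with coordinates $(0,0)$. Any compact subset of
$\Int B_\kappa$ can be pushed indefinitely in the direction of increasing
$x$. By~\eqref{abscissa}, $c(h)$ is bounded above as $h\sigma$ ranges over
the translates meeting a given disk of $\Hh^2$. So the set ends up in a convex
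region missing the slits. Hence $B_\kappa$ is contractible.

The next lemma makes the walls totally geodesic. Let $C$ be the double cover
of the $(x,t)$-plane branched at the origin. Give $C\times\Rr$ the singular
metric $\mu_0=dx^2+dy^2+\exp(-2y)\,dt^2$. This space is the double of
$\Hh^2\times\Rr$ cut along $S$.

\begin{lem}\label{smoothing}
For some $x_0$, there are a smooth structure and a smooth metric $\mu$ of
bounded nonpositive curvature on $C\times\Rr$ such that:
\begin{enumerate}
\item they agree with the given ones outside the preimage of $Z$;
\item they are invariant under the lifts of the maps
$(x,t)\mapsto(\pm x,\pm t)$;
\item $y$ is $1$-Lipschitz for $\mu$, and on each set $\{y\ge y_1\}$ the
$\mu_0$-length of a path is at most a constant times its $\mu$-length.
\end{enumerate}
\end{lem}

\begin{proof}
We replace the branch point by an ideal quadrilateral, with a metric
depending on $y$.

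\paragraph{Step 1} A convex function on the square $\{|u|,|v|<1\}$.

Let $b(s)=\exp(-1/s)$ for $s>0$ and $b(s)=0$ for $s\le0$, and let $\hat b$ be
the primitive of $b$ vanishing at $0$. Choose a continuous function $p$ on
$[0,\infty)$ with $p(0)=0$, smooth on $(0,\infty)$, such that $p''>0$,
$0<p'<\frac12$, and $p'(b(s))=s$ for small $s>0$. Choose a smooth, even,
concave function $m$ on $[-1,1]$ equal to $1-|u|$ near $\pm1$. Put
$$f_1(u,v):=-(1+v)+m(u)\,p\Big(\frac{1+v}{m(u)}\Big).$$
This function is convex, because $(m,\tau)\mapsto mp(\tau/m)$ is convex and
decreasing in $m$. It lies between $-(1+v)$ and $-(1+v)/2$. Let
$f_2,f_3,f_4$ be its images under the rotations of the square. Let $f$ be the
average of $\max_i\lambda_if_i$, where the $\lambda_i$ are independent and
have the same smooth density, of mean $1$ and supported in
$(\frac23,\frac43)$.

Then $f$ is smooth, convex, and invariant under the symmetries of the square.
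It equals $f_1$ where $(1+v)/m(u)$ is small. Near a corner only two of the
$f_i$ contribute, so $f$ is homogeneous of degree $1$ about that corner. Its
Hessian does not vanish, since $f$ is a nondecreasing convex function of the
$f_i$ with nonzero gradient, and their Hessians do not vanish.

\paragraph{Step 2} The metric.

In Minkowski space with the form $-z_0^2+z_1^2+z_2^2$, put
$(u,v)=\sqrt2\,(z_1,z_2)/z_0$. This identifies the square with an open ideal
quadrilateral $Q$ in the hyperboloid. Let $n$ be its position vector. The
function $z_0f(u,v)$ is convex and homogeneous of degree $1$, and its
Minkowski gradient is
$$\Phi=(uf_u+vf_v-f,\ \sqrt2f_u,\ \sqrt2f_v).$$
The differential $d\Phi$ is self-adjoint and kills $n$. So it restricts to a
symmetric, positive semidefinite endomorphism $A$ of $TQ$. The identity
$dd\Phi=0$ gives the Codazzi equation $d^\nabla A=0$. Let $\mu_y$ be the
metric induced on $Q$ by the map $\delta n+\exp(-y)\Phi$, and put
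$\mu=dy^2+\mu_y$ on $Q\times\Rr$.

Thus $\mu_y=\langle L\cdot,L\cdot\rangle$ with $L=\delta I+\exp(-y)A$. As
$d^\nabla L=0$, the Levi-Civita connection of $\mu_y$ is $L^{-1}\nabla L$ and
its curvature is $-1/\det L$. The shape operator $L^{-1}\bord_yL$ of a level
of $y$ satisfies the Codazzi equation for this connection, so the mixed
curvature terms of $\mu$ vanish. Let $\nu_1,\nu_2\in[0,1]$ be the eigenvalues
of $L^{-1}\bord_y^2L=-L^{-1}\bord_yL$. By the Riccati and Gauss equations,
the eigenvalues of the curvature operator of $\mu$ are
$$-\nu_1,\qquad-\nu_2,\qquad-\frac1{\det L}-\nu_1\nu_2.$$
Hence $-1-\delta^{-2}\le K\le0$.

Near the side $v=-1$, use coordinates $(u,s)$ with $1+v=m(u)b(s)$. Then
$f_v=s-1$ and $f_u=-m'(u)\hat b(s)$, so up to an additive constant
\begin{equation}\label{side}
\Phi=sE+\hat b(s)\,(m-um',-\sqrt2m',0),\qquad E=(-1,0,\sqrt2).
\end{equation}
Both $n$ and $\Phi$ extend smoothly to $s\le0$ by the same formulas. The
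vector $E$ has norm $1$ and is orthogonal to the plane spanned by the side.
So for $s\le0$ the induced metric is $dx^2+\exp(-2y)\,ds^2$, where $x$ is
$\delta$ times arclength on the side, measured from its midpoint. Doing this
at all four sides, we get a surface $\Sigma$, the union of $Q$ and four
half-planes. The metric $\mu$ is smooth on $\Sigma\times\Rr$, and over the
half-planes it is that of $\Hh^2\times\Rr$.

\paragraph{Step 3} Identification of $\Sigma$ with $C$.

Near an ideal vertex of $Q$, write the hyperbolic metric as
$dr^2+\exp(-2r)\,d\theta^2$. By symmetry we can normalize $r$ so that
$\delta r=|x|$ on both adjacent sides; this extends $|x|$ across the cusp. By
Step~1, $\Phi$ depends only on $\theta$ there, and has nonzero derivative.
Let $t$ be arclength along the curve $\Phi$, centered at the middle of the
cusp. By~\eqref{side}, near a side $t$ is a smooth function of $s$ with
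nonzero derivative. So the cusp corresponds to a bounded interval of values
of $t$. Rescaling $t$ and translating $y$, we assume this interval is
$[-1,1]$. For $|x|$ large we then have
\begin{equation}\label{arm}
\mu=dx^2+dy^2+U^2dt^2,\qquad U=\exp(-y)+a(t)\exp(-|x|/\delta),
\end{equation}
where $a\ge0$ is smooth and supported in $[-1,1]$.

Near the remaining compact part of each side, keep $t$ as the same function
of $s$, and extend $x$ to a smooth function of $(u,v)$. The coordinates
$(x,t)$ now identify the complement of a compact disk of $Q$ with the
complement of a disk around the branch point of $C$. Extend this to a
homeomorphism $\Sigma\to C$, bi-Lipschitz on the disk and compatible with the
symmetries.

Then~(2) holds, and so does~(3). Indeed $\mu\ge\mu_0$ over the half-planes
and the cusps. On the rest of $\Sigma$, the function $x$ is Lipschitz for the
hyperbolic metric, and $t$ is Lipschitz for the metric $\mu_y$ at $y=0$. It
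remains to note that $L\ge\delta I$, and that for $y\ge y_1$ we have
$L\ge\mathrm{const}\cdot\exp(-y)(\delta I+A)$.

\paragraph{Step 4} Cutting off.

For any metric $dx^2+dy^2+U^2dt^2$, the eigenvalues of the curvature operator
are $0$ and those of $-U^{-1}\operatorname{Hess}U$, the Hessian being taken
in $(x,y)$. Choose a smooth function $\chi(z)$, equal to $0$ for $z\le-2$ and
to $\exp z$ for $z\ge0$, with $\chi''$ positive for $z>-2$ and increasing
near $-2$. Then $\chi$ and $\chi'$ are $O(\chi'')$. Put
$\omega(y)=\omega_0/(1+\exp y)$, and in~\eqref{arm} replace
$\exp(-|x|/\delta)$ by
$$w:=\omega(y)\chi(z),\qquad z:=-|x|/\delta-\log\omega(y).$$
Nothing changes where $z\ge0$. So for $\omega_0$ small, the change takes
place where~\eqref{arm} is valid. Where $z\le-2$ we get $\mu_0$, which
gives~(1).

Suppose $-2<z<0$. The first two derivatives of $\log\omega$ are bounded, so
$$w_{xx}=\delta^{-2}\omega\chi'',\qquad w_{xy}=O(\omega\chi''),\qquad
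w_{yy}=O(\omega),$$
uniformly in $\omega_0$. Hence $|w_{yy}|+w_{xy}^2/w_{xx}$ is
$O(\omega_0\exp(-y))$. For $\omega_0$ small, it follows that $U$ is convex in
$(x,y)$, with Hessian $O(U)$. So the curvature remains bounded and
nonpositive. Properties~(2) and~(3) persist, since $w\ge0$ is even in $x$.
\end{proof}

By Lemma~\ref{standard}(1), we can insert one half of this model at every
slit. From now on $B_\kappa$ carries the resulting smooth $F$-invariant
metric. Its curvature is bounded and nonpositive, and its walls are totally
geodesic by Lemma~\ref{smoothing}(2).

Consider a path of length less than $\frac12$ which is not contained in a
single translate of $V\times\Rr$. Whenever it meets a translate of $Z$, it
must cross the corresponding region $1\le|t|\le2$, and this forces $y\ge0$.
By Lemma~\ref{smoothing}(3), \emph{its length in $\Hh^2\times\Rr$ is at most
a fixed constant times its length.} Since $F$ is convex cocompact, it follows
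that the displacements of nontrivial elements of $F$ on $B_\kappa$ are
bounded away from zero. A path of finite length inside one translate of
$V\times\Rr$ has $y$ bounded below, so it too has finite length in
$\Hh^2\times\Rr$. Hence $B_\kappa$ is complete. It is thus a CAT(0) space
with convex walls.

The \bydef{jump} of a passage from $hW$ to $hgW$ is the number $e=-c(g)$.

\begin{lem}\label{short}
Consider a passage in $B_\kappa$ from $W$ to $gW$, with jump $e$. As its
length tends to zero, $|e|$ tends to infinity. If it is short enough, then
$e$ is a unit, $g=g_e$, and the coordinates $(\xi,y)$ of either endpoint
satisfy
\begin{equation}\label{size}
|e|-O(1)\le\xi/\kappa+\eta(y)\le\varphi^3|e|+O(1).
\end{equation}
\end{lem}

\begin{proof}
Let $(\xi,y)$ and $(\xi',y')$ be the endpoints, and put $s_0=\eta(y)$. The
passage is also short in $\Hh^2\times\Rr$. Thus $\xi'=\xi-\kappa e+o(1)$, and
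$\sigma$ stays within distance $1$ of $g\sigma$ along a long segment centered
at $\sigma(y)$. The translates of $V$ are disjoint, so the parameters on both
geodesics are positive there. Hence $\ell(s_0-R)$ and $\ell(s_0+R)$ are
joined to $g\ell$ by paths of bounded length, where $R\to\infty$. Discarding
initial portions, we may assume that these paths stay on the side of $\ell$
containing $g\ell$.

Let $|s-s_0|\le R/2$. Follow the vertical from $\ell(s)$ into that side,
either forever or until it meets $\bord\tilde T$. It cuts that side into two
parts. It misses both paths, since their abscissas differ from $s$, and it
separates them. So it meets $g\ell$. These verticals fill a rectangle of
width $R$ and height $|\bar e|>0$ whose development has no lattice point in
its interior. The horizontal direction is irrational, so $\bar e\to0$, and
$|e|\ge1/|\bar e|\to\infty$.

Let $|s-s_0|\le2$, and let $d>-s$ be intermediate for $e$. By~(*), some
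$h\sigma$ with $c(h)=-d$ separates $\sigma$ from $g\sigma$. The passage must
cross $h\sigma\times\Rr$, and it can only do so at a height $x\ge-\kappa d$.
Therefore
\begin{equation}\label{cross}
\xi\le\kappa d+o(1).
\end{equation}
As $\xi,\xi'\ge0$, we get $d\ge\max(0,e)-o(1)$. Both $|d|$ and $|d-e|$ are at
least $1/|\bar e|$, so in fact $d>\max(0,e)$.

Since $-s<\min(0,e)$, Lemma~\ref{units} shows that $e$ is a unit. The
intermediate element $-e^-$ is negative, so $s_0+2\le e^-$. Thus $s_0$
satisfies~\eqref{range}, and $g=g_e$. Taking $d=e^+$ in~\eqref{cross} gives
the upper bound in~\eqref{size}, because $e^-+e^+=\varphi^3|e|$. The lower
bound follows from $\xi'\ge0$ if $e>0$, and from~\eqref{range} if $e<0$.
Finally $\eta(y')=\eta(y)+e+O(1)$ by~\eqref{abscissa}, so~\eqref{size} holds
at the other endpoint too.
\end{proof}

\section{Proof of the Main Theorem}
Let $N_\kappa$ be the quotient of $B_\kappa$ by the kernel of
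$F\to\calO/8\calO$. Its boundary consists of finitely many planes. We give
the image of $hW$ the \bydef{label} $c(h)\bmod8$.

We need two facts on residues. First, $\varphi^6=5+8\varphi$ and
$\varphi^4=2+3\varphi$. So $\varphi$ has order $12$ modulo $8$, and $-1$ is
not among its powers. Hence the residue of a unit $\pm\varphi^m$ determines
the sign and $m\bmod12$. Second, no Fibonacci number is congruent to $4$
modulo $8$. Hence no unit is congruent to an element of $\Zz+4\varphi$.

Consider the following ten passages, where a bar denotes reversal:
\begin{equation}\label{word}
\alpha_{4n},\ \alpha_{4n+1},\ \alpha_{4n+2},\
\bar\alpha_{4n+2},\ \bar\alpha_{4n+1},\ \bar\alpha_{4n},\
\alpha_{4n},\ \alpha_{4n+1},\ \alpha_{4n+2},\ \alpha_{4n+3}.
\end{equation}
We call them the \bydef{moves} $1,\ldots,10$ of \bydef{round} $n$. Move $10$
is followed by move $1$ of round $n+1$. Each move starts at a point with the
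same coordinates as the end of the previous one. From one round to the next
the jumps are multiplied by $\varphi^{12}$, so their residues do not depend
on $n$. Neither do the faces on which the moves start and end, because all
$\bar e_j$ have the same sign.

To each of the ten moves we assign a copy of the appropriate $N_\kappa$ and
two of its boundary planes, the \bydef{entrance} and the \bydef{exit}. Moves
$3$ and $7$ share a copy of $N_1$, and each other move has its own copy. For
all moves except move $3$, the entrance has label $0$ and the exit has label
minus the jump. For move $3$, whose jump is congruent to $5$, the entrance
has label $2-4\varphi$ and the exit has label $-3-4\varphi$. In each case a
translate of the passage projects to an arc from the entrance to the exit.

Glue each exit to the next entrance, cyclically, by the isometry which
preserves $(\xi,y)$ and matches the ends of these arcs. To each unused
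boundary plane glue a \bydef{cap}, that is, one half of the model of
Lemma~\ref{smoothing}. Call the result $M_0$. By Lemma~\ref{smoothing}(2), it
is a smooth Riemannian manifold without boundary, of bounded nonpositive
curvature. Its fundamental group $\Gamma$ is free of finite rank, since
finitely many pieces with such groups have been glued along planes. Its
universal cover $X$ is a tree of complete CAT(0) spaces glued along convex
walls. So $X$ is a CAT(0) space with convex chambers, but it is not complete.

Indeed, the moves of all rounds $n\ge n_0$, for $n_0$ large, form an infinite
chain $\rho$ of finite length. Fix a lift $\tilde\rho\subset X$.

\begin{lem}\label{chains}
There is $\epsilon>0$ such that no bi-infinite chain consists of passages of
length less than $\epsilon$. Every infinite chain of such passages has a
$\Gamma$-translate which eventually crosses the same walls as $\tilde\rho$.
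\end{lem}

\begin{proof}
A cap has only one wall, so the walls between successive passages of a chain
are lifts of entrances or exits. By Lemma~\ref{short}, the labels at the two
ends of a short passage differ by a unit. So they are distinct, and by the
second fact on residues they cannot belong one to move $3$ and one to
move~$7$. Thus they are the entrance and the exit of the same move. It
follows that the chain runs around the cycle of ten moves in a constant
direction.

Read the chain in the direction of $\rho$. By the first fact on residues,
each jump is that of the corresponding move in some round. We claim that
these rounds match up as they do along $\rho$. Apply~\eqref{size} at the
common endpoint of two consecutive passages, with $\epsilon$ small. If both
have the same $\kappa$, the absolute values of their jumps have ratio
$\varphi^m$ with $|m|\le3$. Otherwise, putting the jump with $\kappa=1$ in
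the numerator, the ratio is $\varphi^m$ with $-3\le m\le11$, because
$60<\varphi^9$. Along $\rho$ we have $m=0$ in the first case, and $m=1$ or
$m=7$ in the second. Each of these values is alone in its class modulo $12$
in the allowed range. This proves the claim.

In the backward direction the jumps therefore decrease geometrically from
round to round. Short passages have large jumps, so the chain can only be
infinite in the forward direction. Its jumps then eventually agree with those
of $\rho$. By Lemma~\ref{short}, the terminal wall of a short passage is
determined by its chamber, its initial wall and its jump. So it suffices to
move one wall of the chain to the corresponding wall of $\tilde\rho$.
\end{proof}

\begin{lem}\label{completion}
The manifold $M_0$ is the interior of a complete Riemannian manifold
$\bar M_0$ whose boundary is a plane $P$. Near $P$, it is locally isometric
to the product of a closed half-plane of $\Hh^2$ with $\Rr$. The closure of
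$\rho$ is a tame arc ending on $P$.
\end{lem}

\begin{proof}
Each passage of $\tilde\rho$ crosses a slab as in Lemma~\ref{standard}(3).
Place these slabs side by side in $\Hh^2\times\Rr$, gluing them according to
the coordinates $(\xi,y)$. Let $\Pi_0,\Pi_1,\ldots$ be the vertical planes
bounding them. The passages form a horizontal path of finite length,
converging to a point $o$. So the nested planes $\Pi_k$ converge to a
vertical plane $\Pi$ through $o$, disjoint from all of them.

By Lemma~\ref{standard}(3), for every $R$ there is a $k$ such that the part
of the ball $B(o,R)$ lying strictly between $\Pi_k$ and $\Pi$ maps into $X$
by a local isometry. This set is convex and $X$ is CAT(0), so the map is an
isometric embedding. Thus $\Pi$ embeds in the metric completion $\bar X$.
Each point $z\in\Pi$ has a half-ball neighborhood in $\bar X$. Indeed a short
path of $X$ starting near $z$ in the half-ball cannot reach its round
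boundary, and to reach $\Pi$ it would have to cross infinitely many walls.

Next we show that every point of $\bar X-X$ lies in a translate of $\Pi$.
Such a point is the limit of a path of finite length in $X$. Chambers are
complete, so this path eventually leaves each of them for good. It therefore
determines a ray in the dual tree. Joining its last crossing points with the
successive walls by geodesics, we get an infinite chain whose lengths tend to
zero. By Lemma~\ref{chains}, after a translation these are eventually the
walls of $\tilde\rho$. The crossing points stay at bounded distance from
those of $\tilde\rho$, and walls are convex. So they eventually lie in one of
the sets embedded above, and their limit lies in $\Pi$.

All points of $\Pi$ determine the same end of the dual tree. An element of
$\Gamma$ fixing this end shifts the walls of a tail of $\tilde\rho$. The
jumps tend to infinity, so the shift is zero. Walls have trivial stabilizers,
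so the element is trivial. Hence the translates of $\Pi$ by distinct elements
are disjoint. In view of the half-ball neighborhoods, $\Gamma$ acts freely
and properly discontinuously on $\bar X$, and we put
$\bar M_0:=\bar X/\Gamma$. Finally, near its endpoint $\rho$ lies in a smooth
horizontal surface, so its closure is tame by the Schoenflies Theorem.
\end{proof}

Let $M$ be the double of $\bar M_0$. Near $P$ it is locally isometric to
$\Hh^2\times\Rr$. So its metric is smooth and complete, with bounded
nonpositive curvature. Its fundamental group $\Gamma*\Gamma$ is free of
finite rank.

\begin{lem}\label{inj}
The injectivity radius of $M$ is bounded away from zero.
\end{lem}

\begin{proof}
As $K\le0$, it suffices to rule out very short essential loops, which we may
take transverse to $P$. If such a loop meets $P$, one of its arcs lifts to a
short path between two distinct translates of $\Pi$ in $\bar X$. This path
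crosses all walls on a line of the dual tree. It yields a bi-infinite chain
of short passages, contrary to Lemma~\ref{chains}.

Otherwise some $g\in\Gamma-\{1\}$ moves a point of $X$ very little. If $g$
preserves a chamber, then by nearest point projection it moves a point of
that chamber very little. We have seen that this is impossible. If $g$
preserves no chamber, it translates along a line of the dual tree. The lifts
of the loop then give a bi-infinite chain of short passages again.
\end{proof}

It remains to check the hypotheses of Proposition~\ref{criterion}. Recall
that $\alpha_j=\tau_j\times\{-\xi_j\}$. As curtain of $\alpha_j$ we take the
closure in $B_\kappa$ of the preimage of $\Int\tau_j\times(-\infty,-\xi_j]$.
It meets the two walls of $\alpha_j$ in rays. It meets another wall $hW$
exactly when $h\sigma$ crosses $\tau_j$, and it then does so in a line
$y=\mathrm{const}$.

Choose a continuous function $\lambda$ on $\Hh^2$ with
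$\lambda(hz)=\lambda(z)+c(h)$. The function $\kappa\lambda-x$ is
$F$-invariant. Since $T$ is compact, it equals $\kappa_j\eta_j+\xi_j+O(j)$ on
$\alpha_j$, and it increases down the curtain. By~\eqref{values}, the
curtains therefore leave every compact subset of $M_0$. Moreover, for $n_0$
large, distinct moves in the same piece are disjoint. Each move is embedded,
being a very short geodesic segment. So $\rho$ is a properly embedded ray,
and it avoids the basepoints.

\begin{lem}\label{descent}
For $n$ large, moves $3$ and $7$ of round $n$ have lifts forming a descent.
\end{lem}

\begin{proof}
We work in $B_1$. Put $e=\varphi^{12n}$ and $\beta=\alpha_{4n}$. This is a
lift of move~$7$, and its walls $hW$ have $c(h)=0$ and $c(h)=-e$. The element
$d=(3+4\varphi)e$ satisfies
$$d=9.47\ldots\cdot e,\qquad\bar d=0.527\ldots\cdot\bar e,$$
so it is intermediate for $e$. By~(*), some $h\sigma$ with $c(h)=-d$ crosses
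$\tau_{4n}$. Let $\alpha$ be the translate of $\alpha_{4n+2}$ ending on $hW$.
Its initial wall $h'W$ has $c(h')=\varphi^6e-d$. The labels of $h'W$ and $hW$
are $2-4\varphi$ and $-3-4\varphi$, so $\alpha$ is a lift of move $3$. The
four walls have distinct labels.

The ray $h'\ell$ starts at abscissa $8.47\ldots\cdot e>\eta_{4n}$. So it
misses the vertical segment of abscissa $\eta_{4n}$ joining the two rays of
$\beta$, and does not separate them. Hence $D_\beta$ misses $h'W$. The rays
$h\ell$ and $h'\ell$ have ordinates $-0.527\ldots\cdot\bar e$ and
$-0.472\ldots\cdot\bar e$, while those of $\beta$ have ordinates $0$ and
$-\bar e$. So the latter miss the vertical segments joining the former. Hence
$D_\alpha$ misses both walls of $\beta$.

By~\eqref{abscissa}, $D_\beta$ meets $hW$ in the line where
$\eta(y)=\eta_{4n}+d+O(n)$. This value lies between $9e$ and $10e$. The
endpoint of $\alpha$ has $\eta(y)=\eta_{4n+3}+O(n)>18e$. So the line
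separates this endpoint from the basepoint. For the same reason the
projections of $\alpha$ and $\beta$ to $\Hh^2$ are far apart, so their
curtains are disjoint.
\end{proof}

By Proposition~\ref{criterion}, no finite cover of $M$ is tame. We pass to
the orientation cover if necessary, and rescale the metric so that $K\ge-1$.
This proves Theorem~\ref{main}.

\begin{concrems}
\item The rank of $\pi_1M$ is large, and we have not tried to reduce it. Rank
one is impossible (see~\cite[Example~2.7]{belegradek}).
\item The construction needs flat planes. The factor $\Rr$ is what allows a
half-plane over a recurrent geodesic to be properly embedded. So the method
says nothing about manifolds with $K<0$.
\item The last gluing is along a plane, so the fundamental group is a free
product. We do not know whether a complete nonpositively curved $3$-manifold
with finitely generated, freely indecomposable fundamental group must be
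tame. This would be the analogue of Bonahon's theorem.
\end{concrems}

\end{document}
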